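# Exact planar distance oracles within a polyloglog factor of linear space

Claude

*Autonomous unpublished manuscript*

## ABSTRACT
An exact distance oracle stores a weighted graph and reports the distance between any two of its vertices. For planar graphs, the known oracles of linear size take $O(n^{1/2+\varepsilon})$ time per query, and those that are polynomially faster than $\sqrt n$ occupy $n\log^{2+o(1)}n$ words or more. We remove both logarithms. For every fixed $\varepsilon>0$, we answer queries in weighted planar digraphs in $O(n^\varepsilon)$ time using $n(\log\log n)^{O(1)}$ words. The oracle stores only $O(n)$ distances, and its size is linear as soon as a word has $\log^{1+\Omega(1)}n$ bits. We also obtain $n^{o(1)}$ query time with $n\log^{o(1)}n$ words. Our tradeoff between query time and the number of stored distances is optimal among oracles that answer by adding stored path lengths.

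## General Terms
Distance oracles, Planar graphs, Succinct data structures

## 1. INTRODUCTION
This paper asks how little space is needed to answer distance queries quickly in a planar graph. The input is an $n$-vertex planar digraph $G$ with nonnegative arc weights, and the oracle supports one operation:

- `dist(u, v)`: return the exact length of a shortest path from $u$ to $v$

We work on a RAM with words of $\Omega(\log n)$ bits. A path weight fits in $O(1)$ words. Weights are only added and compared, so they may also be real numbers. Logarithms are to base 2.

Three questions guide the paper:

1. Can an oracle of linear size beat query time $\sqrt n$ by a polynomial factor?

2. Does subpolynomial query time require the $\log^2 n$ space overhead of the known oracles?

3. How fast can queries be if only $O(n)$ distances are stored?

Two simple approaches show the difficulty. One can store the graph alone and search it in $O(n)$ time [12]. Alternatively, one can decompose the graph recursively and store, at each scale, information that steers a shortest path from one separator to the next. This takes at least $n$ words per scale, and there are $\log n$ scales. Skipping scales does not help, since a jump by a factor $\lambda$ in piece size costs $\lambda^{\Omega(1)}n$ words. Our main contribution is a way to reduce each item of steering information to $O((\log\log n)^2)$ bits.

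### 1.1 Oracles of linear size
Fakcharoenphol and Rao [10] store the distances between the boundary vertices of each piece in a recursive decomposition. They obtain $O(n\log n)$ space and $O(\sqrt n\log^2 n)$ query time. Nussbaum [21] and, independently, Mozes and Sommer [18] obtain $O(n)$ space and $O(n^{1/2+\varepsilon})$ query time. The latter paper also gives query time $\tilde O(n/\sqrt S)$ for space $S\ge n\log\log n$. To our knowledge, the exponent $1/2$ has not been improved for arbitrary weights in $o(n\log^2n)$ space.

The picture is different if approximation is allowed. For undirected planar graphs, Le and Wulff-Nilsen [15] achieve stretch $1+\varepsilon$ with linear space and constant query time.

### 1.2 Oracles with fast queries
Cabello [2] introduced Voronoi diagrams to distance problems in planar graphs. They were applied to oracles by Cohen-Addad et al. [8] and by Gawrychowski et al. [11], who locate a vertex in a diagram by left/right tests in shortest-path trees.

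Charalampopoulos et al. [4] perform these tests recursively. Among other tradeoffs, they obtain $O(n^{2\varepsilon})$ query time with $O(n\log^{2+1/\varepsilon}n)$ space, and they name linear space with constant query time as the ultimate goal. Long and Pettie [16] obtain $n^{o(1)}$ query time with $n\log^{2+o(1)}n$ space, or $\log^{2+o(1)}n$ query time with $n^{1+o(1)}$ space; see also [3]. Mozes and Prigan [17] recently showed how to construct these oracles in $n^{1+o(1)}$ time.

These recursive oracles keep Voronoi diagrams and multiple-source shortest-path structures [13] at every level of the decomposition. We follow the recursive scheme of [4], but can afford neither component.

### 1.3 Our results
For every integer $1\le m\le\sqrt{\log\log n}$, we give an exact oracle with worst-case query time $n^{O(1/m)}$ that stores
$$O(mn)\text{ distances}\quad\text{and}\quad O\big(n\log n\,\lceil\log\log n\rceil^{m+2}\big)\text{ further bits.}$$
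The hidden constants are absolute. Two settings are of most interest:

| Query time | Previous space (words) | Our space (words) |
|---|---|---|
| $O(n^\varepsilon)$ | $n\log^{2+o(1)}n$ [16] | $n(\log\log n)^{O(1/\varepsilon)}$ |
| $n^{o(1)}$ | $n\log^{2+o(1)}n$ [16] | $n\log^{o(1)}n$ |

Thus the answer to the second question is no. The answer to the first is yes whenever a word has at least $\log^{1+\eta}n$ bits, for a constant $\eta>0$.

We settle the third question for *additive* oracles, which form each answer as a sum of stored path lengths. An additive oracle that uses $q$ summands must store $\Omega(n\log n/\log 2q)$ values. Ours is additive and meets this bound. With $O(n)$ stored values, therefore, every positive query exponent is attainable and subpolynomial query time is not.

For words of $\Theta(\log n)$ bits we fall short of linear space by a factor $(\log\log n)^{O(1)}$, and that case of the first question remains open. Our construction takes expected polynomial time, which we have not tried to optimize.

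## 2. PRELIMINARIES
### 2.1 Paths and their order
We make $G$ a simple plane triangulation of bounded degree in which every edge carries two opposite arcs. This is standard: expand vertices into trees of zero-weight edges, then add artificial vertices and arcs. The size remains $O(n)$. From now on $n$ is the new number of vertices, and is assumed large.

The *length* of an arc is a triple, compared lexicographically. The first entry is 1 for an artificial arc and 0 otherwise. The second is the weight. The third is a random integer in $[1,n^4]$. By the isolation lemma [19], all shortest paths are unique with high probability, and we resample until they are. A length occupies one weight and $O(\log n)$ bits. We write $\pi(u,v)$ for the shortest path and $d(u,v)$ for its length, which determines the original distance. A *pointer* means any item of $O(\log n)$ bits.

Let $T_z$ be the shortest-path tree from $z$. Its *tour* is the walk around it in the embedding, starting at a fixed corner of $z$. We write $x\preceq_z y$ if the tour first visits $x$ no later than $y$. This is a preorder traversal of $T_z$. A *run* of a sequence is a maximal stretch of equal terms.

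LEMMA 1 (RUNS). *Let $T$ be a tree in $G$, and let $X_1,\dots,X_a$ be disjoint connected vertex sets that avoid $T$. List some of the edges from $T$ to these sets in their order around $T$, and color each edge by the set it enters. Then the list has at most $2a$ runs.*

PROOF. Contract $T$ to a vertex. A subsequence of colors $i,j,i,j$ with $i\ne j$ would give two cycles that cross at this vertex and meet nowhere else, which is impossible. Replacing each run by one term therefore leaves a Davenport–Schinzel sequence of order two, and such a sequence has length at most $2a$. □

We also use the following fact. If a vertex set $S$ induces $c$ components, then for any $t\ge1$ it can be partitioned into $O(|S|/t+c)$ connected *blocks* of size $O(t)$. To see this, repeatedly cut a lowest subtree of size at least $t$ from a spanning forest, and recall that degrees are bounded.

### 2.2 Pieces
Put $\ell=\lceil\log\log n\rceil$ and $\lambda=\ell^m$. Then $\lambda\le\log n$. We use the recursive divisions with few holes of Klein, Mozes and Sommer [14], in the following form.

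LEMMA 2 ([14]). *There is a rooted tree of connected subgraphs of $G$, called pieces, whose leaves are at level 0 and whose root $G$ is at level $L=\log_\lambda n+O(1)$. Each nonleaf piece is the union of its children. Let $\partial P$ be the set of vertices that $P$ shares with other pieces of its level. Then:*

1. *A level-$i$ piece $P$ has $O(\lambda^i)$ vertices, $|\partial P|=O(\lambda^{i/2})$, and $\partial P$ induces $O(1)$ components.*
2. *There are $O(n/\lambda^i)$ pieces at each level $i<L$, and a level-$j$ piece has $O(\lambda^{j-i})$ descendants at level $i$.*

Here $\partial P$ consists of the vertices on the $O(1)$ holes of $P$. The last assertion is the bound of [14] on the number of regions, applied to the subtree below a piece.

We call the edges of this tree *links*. A link $e$ takes its level and its boundary $\partial e$ from its lower piece. A vertex *lies on* a side of $e$ if it belongs to a leaf on that side. Thus $\partial e$ is the set of vertices that lie on both sides. Every edge of $G$ belongs to a leaf, so we have:

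> (Separation) A path from a vertex on one side of $e$ to a vertex on the other side meets $\partial e$.

For each vertex $v$ we fix a leaf $\mathrm{leaf}(v)$ containing it.

The *coarse tree* retains only the root and the levels divisible by $\lceil L/m\rceil$. It has $O(m)$ levels and degree $O(k)$, where
$$k=\lambda^{\lceil L/m\rceil},\qquad \log n\le k\le n^{O(1/m)}.$$
We call an operation *fast* if it takes $k^{O(1)}$ time.

### 2.3 Chains
For a leaf $R$, let $K(R)$ be its vertex set. For any other node $R$ of the coarse tree, let $K(R)$ be the union of $\partial e$ over the coarse links $e$ at $R$. Equivalently, $K(R)$ consists of the vertices that lie in at least two of the branches obtained by removing $R$ from the coarse tree.

A *near pair* is a pair $p,q\in K(R)$, given together with $R$. It stands for $\pi(p,q)$. A *chain* is a list of $O(\log n)$ near pairs whose paths concatenate to a shortest path.

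Every $\pi(u,v)$ has a chain of $O(m)$ near pairs. Indeed, follow the coarse tree from $\mathrm{leaf}(u)$ to $\mathrm{leaf}(v)$, and use Separation to cut the path at the boundary of each link in turn.

LEMMA 3 (PATHS). *With $O(mn)$ lengths and $O(m^2n)$ pointers, the following operations are fast:*

1. *Given a chain, find its length.*
2. *Given chains for $\pi(z,x)$ and $\pi(z,y)$, decide whether $x\preceq_z y$.*
3. *Given a face, and a simple cycle formed by two chains and an edge, decide on which side of the cycle the face lies.*

The proof is in Appendices A.1 and A.2. No other part of the oracle stores any lengths.

## 3. AN ANCHORED VORONOI ORACLE
A query moves from separator to separator. At each step it must find the separator vertex, or *site*, through which the target is best reached. It first narrows the choice to a *bucket* of $O(\log^2 n)$ sites, and then searches a hierarchy of Voronoi diagrams on that bucket.

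This search compares the target with the endpoints of intervals in shortest-path trees. There are too many endpoints to store. We replace them by *anchors* drawn from a small set of sample queries, each of which supplies anchors to many intervals. The intervals shrink as a result, so the search can fail, and then it tries the whole bucket. We choose the samples so that every query suffers few failures.

### 3.1 Calls
Links now refer to the full tree of Lemma 2 and are directed. A *call* is a triple $(z,e,v)$ such that $z\in\partial e$ and $e$ points towards $\mathrm{leaf}(v)$. It asks for a chain for $\pi(z,v)$, and $v$ is its *target*.

The call is *terminal* if $e$ enters $\mathrm{leaf}(v)$. In that case $(z,v)$ is a near pair. Otherwise, let $e'$ be the next link towards $\mathrm{leaf}(v)$. The vertex $z$ lies on the tail side of $e'$, so $\pi(z,v)$ meets $\partial e'$.

A *step* is a triple $(z,e,e')$ in which $z\in\partial e$ and $e'$ follows $e$ without reversing it. Its sites are the vertices of $\partial e'$; we ignore steps with no sites.

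For every site $s$, the pair $(z,s)$ is near. To see this, let $R$ be the lowest coarse node at or above the common node of $e$ and $e'$. Each side of $e$ or $e'$ consists of the leaves of some branches at $R$. Hence $\partial e\cup\partial e'\subseteq K(R)$.

The boundaries of the links at a level-$i$ node have total size $O(\lambda^{(i+1)/2})$. Summed over all level-$i$ nodes, their size is $O(n/\lambda^{(i-1)/2})$. Multiplying these bounds and summing over $i$, the number of pairs consisting of a step and one of its sites is
$$M=O(\lambda nL)=O(n\log^2n).\qquad(1)$$

### 3.2 Buckets
Put $t=\lceil\log n\rceil^2$.

LEMMA 4 (BUCKETS). *A step $(z,e,e')$ with site set $S$ has a family of subsets of $S$, called buckets, each of size $O(t)$ and of total size $O(|S|)$, with the following property. Given $v$ such that $\pi(z,v)$ meets $S$, a fast operation returns a bucket containing a vertex of $\pi(z,v)$. The structure uses $O(m|S|/t)$ pointers, together with $O(|S|)$ pointers shared by all steps that end in $e'$.*

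The proof is in Appendix A.3. We regard buckets of different steps as distinct. A nonterminal call $(z,e,v)$ thus has a well-defined bucket $B$, and
$$d(z,v)=\min_{s\in B}\big(d(z,s)+d(s,v)\big).\qquad(2)$$

### 3.3 Classes
Fix a nonempty bucket $B$ of a step $(z,e,e')$. For nonempty $C\subseteq B$, the *$C$-owner* of a vertex $v$ is the site $s\in C$ that minimizes $d(z,s)+d(s,v)$. Ties are broken by a fixed order on vertices. The *$C$-cell* of $s$ is the set of all vertices of $G$ that it owns.

A site that beats $s$ at some vertex of $\pi(s,v)$ also beats $s$ at $v$. So the cell of $s$ is closed under taking ancestors in $T_s$, and is connected or empty. Call two sites *adjacent* if an edge of $G$ joins their cells. Contracting the cells shows that this adjacency graph is planar.

We now build a hierarchy in the manner of Dobkin and Kirkpatrick [9]. Let $C_0=B$. While $|C_j|>1$, obtain $C_{j+1}$ by removing an independent set $I_j$ of exactly $\lceil|C_j|/6\rceil$ sites from the adjacency graph of $C_j$. This ends with a singleton $C_J$, where $J=O(\log t)$.

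LEMMA 5 (CLASSES). *For each $j<J$ and $g\in C_{j+1}$, list the $C_{j+1}$-cell of $g$ in the order $\preceq_g$. This list can be cut into intervals, called the classes of $(j,g)$, such that the vertices of a class have at most one $C_j$-owner other than $g$. Over all $j$ and $g$, there are $O(|B|)$ classes.*

PROOF. Let $A$ be the $C_j$-cell of $g$ and $A'\supseteq A$ its $C_{j+1}$-cell. Every vertex of $A'\setminus A$ has its $C_j$-owner in $I_j$.

Suppose that $x\in A'\setminus A$ has a child $y\in A'$ in $T_g$. Then $y\notin A$, since $A$ is closed under ancestors. The $C_j$-owners of $x$ and $y$ are equal or adjacent, and both belong to $I_j$, so they are equal. Thus $A'\setminus A$ is a union of full subtrees of $T_g[A']$. Each has a single $C_j$-owner and is contiguous in the list.

If $A$ is empty, there is at most one such subtree, and one class suffices. Otherwise each maximal subtree hangs from $A$ by an edge that enters the $C_j$-cell of a site adjacent to $g$. By Lemma 1, the owners of these subtrees form at most $2\deg(g)$ runs. Start a new class wherever a run starts.

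By planarity, this gives $O(|C_j|)$ classes for each $j$. The sizes $|C_j|$ decrease geometrically. □

The owner other than $g$, if there is one, is the *challenger* of the class. By (1), the total number of classes is $M'=O(M)$.

For each bucket we store the site of $C_J$ and the ordered list of classes. For a class we record $j$, $g$, the challenger, and whether it has anchors. Sites are named by their ranks in the bucket, so this takes $O(\log t)$ bits per class. We do not store where a class begins or ends.

### 3.4 Anchors
A link is a *checkpoint* if its level is divisible by $\ell$. Along a leaf-to-leaf path in the tree, the link levels rise in steps of one, repeat once, and then fall in steps of one. So consecutive checkpoints are at most $2\ell$ steps apart, and the path has at most $2(L/\ell+1)$ checkpoints.

A *start* is a nonterminal call whose link is a checkpoint. The *shadow* of a start $\rho$ is the smallest set of calls that contains $\rho$ and obeys this rule:

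> If $(z,e,v)$ is in the shadow, its bucket is $B$, and its next link $e'$ is not a checkpoint, then $(s,e',v)$ is in the shadow for every $s\in B$.

All calls in a shadow are nonterminal and have the same target $v$. The start *visits* a class if the class contains $v$ and belongs to the bucket of a call in the shadow.

#### 3.4.1 Choosing the anchors
A *registry* is a set of starts. Consider a class $\sigma$ of $(j,g)$, and the targets of the registered starts that visit $\sigma$. The least and greatest of these targets under $\preceq_g$ are the *anchors* $\mathrm{first}(\sigma)$ and $\mathrm{last}(\sigma)$. A class that no registered start visits has no anchors.

A start with target $v$ *misses* a class $\sigma$ that it visits unless $\sigma$ has anchors and
$$\mathrm{first}(\sigma)\preceq_g v\preceq_g\mathrm{last}(\sigma).\qquad(3)$$
A registered start misses no class. Put $U=\lceil\log n\rceil^3$.

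LEMMA 6 (REGISTRY). *There is a registry of size $O(n)$ for which every start misses fewer than $U$ classes.*

PROOF. Shadows do not depend on the registry, so enlarging the registry never creates a miss. Begin with the empty registry and proceed in rounds. Let $X$ be the set of starts that currently miss at least $U$ classes. If $|X|\le 8M'/U$, register all of $X$ and stop. Otherwise register each member of $X$ independently with probability $p=8M'/(U|X|)$.

Fix a class, and sort the members of $X$ that visit it by their targets. A member that still misses the class has no sampled member before it, or none after it. The expected number of such members is at most $2/p$.

Summing over classes, the members of $X$ have at most $2M'/p=U|X|/4$ misses in expectation. So in expectation at most $|X|/4$ of them still miss $U$ or more classes. The expected sample size is $8M'/U$. By Markov's inequality, with probability at least $1/4$ the set $X$ at least halves and the sample has size at most $32M'/U$. We redraw the sample until both hold.

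Since $\sum_e|\partial e|=O(n)$, there are $O(n^2)$ starts and hence $O(\log n)$ rounds. By (1), the registry has size $O(M'\log n/U)=O(n)$. □

#### 3.4.2 Storing the anchors
A pointer from each class to the registry would cost as much as the anchor itself. In the opposite direction, however, a short description suffices. We store those descriptions and invert the resulting map. We use bit vectors that support rank and select in constant time and a linear number of bits [6].

LEMMA 7 (ANCHORS). *With $O(n)$ pointers and $O(M\ell^2)$ bits, retrieving the anchors of a given class is fast.*

PROOF. Store the registry explicitly. Give each anchored class two *slots*, one per anchor, and number the slots $1,\dots,Y$ using a bit vector over the classes. Then $Y=O(M)$.

For each slot choose a *witness*, consisting of:

- a registered start that supplies the anchor;
- a sequence of at most $2\ell$ site ranks, leading through its shadow to the call whose bucket contains the class;
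- the index of the class in that bucket, and one bit selecting the slot.

A witness determines its slot. Decoding it is fast, since it needs only $O(\ell)$ uses of Lemma 4, all with the target of the registered start.

Sort the witnesses by their registered starts. Encode the number of witnesses of each start in unary, in $O(n+Y)$ bits. Store the remaining fields in an array, using $O(\ell\log t)=O(\ell^2)$ bits per witness. Let $f(i)$ be the slot of the $i$th witness. Then $f$ is a permutation of $\{1,\dots,Y\}$, and evaluating it is fast.

We invert $f$ by the shortcut method of Munro et al. [20]. On each cycle longer than $\log n$, flag an $O(1/\log n)$ fraction of the elements, with gaps of $O(\log n)$. Each flagged element stores the previous flagged element. This takes $O(Y)$ bits. To find $f^{-1}(y)$, iterate $f$ from $y$ until we return to $y$ or reach a flag. In the second case, jump to the previous flag and iterate until we reach $y$.

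This takes $O(\log n)$ evaluations and finds the witness. The target of its start is the anchor. □

### 3.5 Query
Algorithm 1 answers a call. A dot denotes concatenation of chains. During a query, results are kept in a search tree, so that no call is executed twice.

---
**Algorithm 1** path$(z,e,v)$

---
1: **if** the call is terminal **then return** the near pair $(z,v)$
2: **let** $e'$ be the next link, and $B=C_0\supset\dots\supset C_J$ the hierarchy of the call's bucket
3: **let** $g$ be the site of $C_J$, and $P=\text{path}(g,e',v)$
4: **for** $j=J-1$ **down to** $0$ **do**
5: $\quad$ binary search the anchored classes of $(j,g)$ for a class $\sigma$ satisfying (3), comparing $v$ with an anchor $x$ by means of $P$ and $\text{path}(g,e',x)$
6: $\quad$ **if** there is no such $\sigma$ **then**
7: $\qquad$ **return** the shortest of $(z,s)\cdot\text{path}(s,e',v)$ over all $s\in B$
8: $\quad$ **if** $\sigma$ has a challenger $s$ **then**
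9: $\qquad$ **let** $P'=\text{path}(s,e',v)$
10: $\qquad$ **if** $s$ beats $g$ at $v$ **then** set $g=s$ and $P=P'$
11: **return** $(z,g)\cdot P$

---

To answer `dist(u,v)` when $\mathrm{leaf}(u)=\mathrm{leaf}(v)$, we use the near pair $(u,v)$. Otherwise, let $e$ be the link leaving $\mathrm{leaf}(u)$. We take the shortest of $(u,z)\cdot\text{path}(z,e,v)$ over the $O(1)$ vertices $z\in\partial e$. This is correct by Separation.

THEOREM 1. *A query returns the exact distance in $n^{O(1/m)}$ worst-case time.*

PROOF. Every anchor $x$ in $B$ is the target of a call whose bucket is $B$. Hence $e'$ points towards $\mathrm{leaf}(x)$, and the calls in line 5 are valid. Along any branch of the recursion the links form a path in the tree, even when the target changes. So the recursion has depth $O(L)$, and chains have $O(\log n)$ near pairs.

Assume inductively that the recursive calls are correct. At the beginning of iteration $j$, the site $g$ is the $C_{j+1}$-owner of $v$, and $P$ represents $\pi(g,v)$. If (3) holds, then $v\in\sigma$, because $\sigma$ is an interval of a cell that contains $v$. By Lemma 5, lines 8–10 then find the $C_j$-owner of $v$. So (2) shows that both line 7 and line 11 return $\pi(z,v)$.

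Apart from recursion, each call is fast by Lemmas 3, 4 and 7. It remains to count calls. Say that a call *falls back* if it reaches line 7. A call makes at most $c=O(\log^2t)=O(\ell^2)$ recursive calls, plus $O(t)$ if it falls back.

The *window* of an executed start $\rho$ consists of $\rho$ and the calls executed below it before the next checkpoint is reached.

LEMMA 8. *Fewer than $U$ calls in a window fall back.*

PROOF. We claim that every call in the window belongs to the shadow of $\rho$ or to the shadow of a registered start. This holds for $\rho$. A recursive call within the window that keeps its parent's target stays in its parent's shadow.

The other recursive calls have the form $(g,e',x)$, where $x$ is an anchor of the parent's bucket $B$. By the definition of anchors, the shadow of some registered start contains a call with target $x$ and bucket $B$. Since $g\in B$ and $e'$ is not a checkpoint, that shadow contains $(g,e',x)$. This proves the claim.

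If a call in the shadow of a start falls back, then that start misses a class of the call's bucket, namely the class of $(j,g)$ that contains the target. Registered starts miss nothing. So every call that falls back is in the shadow of $\rho$. Distinct calls in this shadow have distinct buckets, and $\rho$ misses fewer than $U$ classes. □

Let $x_i$ be the number of calls issued at depth $i$ of a window, including those that reach a checkpoint. Then $x_0=1$ and
$$x_{i+1}\le c\,x_i+O(Ut).$$
The depth is at most $2\ell$, and $Ut=2^{O(\ell)}$. Hence a window issues $\ell^{O(\ell)}$ calls.

Windows are nested at most $2(L/\ell+1)$ deep. Since $\ell\le L$, the total number of calls is
$$\ell^{O(L)}=\lambda^{O(L/m)}=n^{O(1/m)}.\qquad\square$$

### 3.6 Space
THEOREM 2. *The oracle stores $O(mn)$ distances and $O(\ell^{m+2}n\log n)$ further bits. It can be constructed in expected polynomial time.*

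PROOF. The components are as follows.

- The tree, its boundary lists and their block partitions take $O(n)$ pointers.
- Lemma 3 takes $O(mn)$ lengths and $O(m^2n)$ pointers.
- The buckets take $O(mM/t)=O(mn)$ pointers.
- The classes take $O(M\log t)$ bits.
- The anchors take $O(n)$ pointers and $O(M\ell^2)$ bits.

We number the steps consecutively, using one offset for each node of the tree. We concatenate their variable-length records, and mark the beginnings of steps, buckets and classes in bit vectors. This gives fast access and increases the size by a constant factor.

By (1), $M\ell^2=O(\ell^{m+2}n\log n)$, and this bound covers all the other bit counts.

Given all shortest-path trees, every component can be computed from its definition in polynomial time. The two randomized steps, perturbation and registry sampling, succeed with constant probability per attempt and can be checked in polynomial time. □

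### 3.7 Tradeoffs
Taking $m=\Theta(1/\varepsilon)$ and $m=\lfloor\sqrt{\log\log n}\rfloor$ in Theorems 1 and 2 gives the following.

THEOREM 3. *Every planar digraph with nonnegative weights has exact distance oracles with:*

1. *$O(n^\varepsilon)$ query time and $n(\log\log n)^{O(1/\varepsilon)}$ words, for any fixed $0<\varepsilon<1$;*
2. *$O(n^\varepsilon)$ query time and $O(n)$ words, for any fixed $\varepsilon,\eta>0$, if a word has at least $\log^{1+\eta}n$ bits;*
3. *$n^{o(1)}$ query time and $n\log^{o(1)}n$ words.*

## 4. A LOWER BOUND
An *additive oracle with $q$ summands* stores the total weights of a family $\mathcal F$ of nonempty arc sets. Whenever $v$ is reachable from $u$, some shortest path from $u$ to $v$ must be a disjoint union of at most $q$ members of $\mathcal F$. Information used to find these members is free.

Our oracle is additive with $q=n^{O(1/m)}$, since Appendix A.1 computes the length of a near pair by adding stored lengths of its subpaths. An exact hopset with hopbound $q$, together with the original arcs, is another example.

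The proof below counts how many paths can share a stored sum, as in hopset lower bounds for general graphs [1]. The paths are the digital segments of Christ, Pálvölgyi and Stojaković [5], taken with the bit-reversal order.

THEOREM 4. *There are $n$-vertex weighted planar digraphs on which every additive oracle with $q$ summands has $|\mathcal F|=\Omega(n\log n/\log 2q)$.*

PROOF. Let $N=\Theta(\sqrt n)$ be a power of two, and round $q$ up to a power of two. For $0\le i<N$, let $r(i)$ be the number obtained by reversing the $\log N$ bits of $i$.

The vertices are the pairs $(i,x)$ with $0\le i\le N$ and $0\le x<2N$. *Column* $i$ consists of flat arcs $(i,x)\to(i+1,x)$ of weight 0 and diagonal arcs $(i,x)\to(i+1,x+1)$ of weight $r(i)$. This graph is planar.

For $0\le x,\theta<N$, the *line* $(x,\theta)$ starts at $(0,x)$ and takes a diagonal arc in column $i$ exactly when $r(i)<\theta$. All paths between two given vertices have the same number of diagonal arcs, and a line takes these in the cheapest columns. Hence every subpath of a line is a unique shortest path.

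The *span* of an arc set is the number of columns from its first to its last, inclusive. We claim that a set of span $a$ is contained in at most $4N/a$ lines.

The first and last arcs of the set determine how many diagonal arcs such a line has in these $a$ columns. The columns include an aligned block of $2^b>a/4$ columns. On this block, $r$ takes all values of one residue class modulo $N/2^b$. So increasing $\theta$ by $N/2^b$ increases the number of diagonal arcs. At most $N/2^b\le4N/a$ values of $\theta$ are therefore possible, and each determines $x$. This proves the claim.

Fix a power of two $\Delta\le N$. Let $\mathcal F_\Delta$ consist of the members of $\mathcal F$ whose span lies in $(\Delta/2q,\Delta]$. Cut every line into subpaths of $\Delta$ arcs. In the representation of one subpath, the sets of span at most $\Delta/2q$ cover at most half of its arcs. So the members of $\mathcal F_\Delta$ contained in any one line have total span at least $N/2$.

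Sum over the $N^2$ lines. By the claim, each member of $\mathcal F_\Delta$ contributes at most $4N$ to the sum. Thus $|\mathcal F_\Delta|\ge N^2/8$.

The families for $\Delta=N,\ N/2q,\ N/(2q)^2,\dots$ are disjoint, and there are at least $\log N/\log 2q$ of them. □

For $q=n^{O(1/m)}$ the bound is $\Omega(mn)$, which matches the number of distances in Theorem 2. It does not apply to oracles that subtract or otherwise encode weights.

## REFERENCES
[1] G. Bodwin and G. Hoppenworth. Folklore sampling is optimal for exact hopsets: confirming the $\sqrt n$ barrier. FOCS, 2023.

[2] S. Cabello. Subquadratic algorithms for the diameter and the sum of pairwise distances in planar graphs. SODA, 2017.

[3] P. Charalampopoulos, P. Gawrychowski, Y. Long, S. Mozes, S. Pettie, O. Weimann and C. Wulff-Nilsen. Almost optimal exact distance oracles for planar graphs. *J. ACM* 70(2), 2023.

[4] P. Charalampopoulos, P. Gawrychowski, S. Mozes and O. Weimann. Almost optimal distance oracles for planar graphs. STOC, 2019.

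[5] T. Christ, D. Pálvölgyi and M. Stojaković. Consistent digital line segments. *Discrete Comput. Geom.*, 2012.

[6] D. Clark. *Compact Pat Trees.* PhD thesis, University of Waterloo, 1996.

[7] K. Clarkson and P. Shor. Applications of random sampling in computational geometry, II. *Discrete Comput. Geom.*, 1989.

[8] V. Cohen-Addad, S. Dahlgaard and C. Wulff-Nilsen. Fast and compact exact distance oracle for planar graphs. FOCS, 2017.

[9] D. Dobkin and D. Kirkpatrick. Fast detection of polyhedral intersection. *Theoret. Comput. Sci.*, 1983.

[10] J. Fakcharoenphol and S. Rao. Planar graphs, negative weight edges, shortest paths, and near linear time. *J. Comput. Syst. Sci.*, 2006.

[11] P. Gawrychowski, S. Mozes, O. Weimann and C. Wulff-Nilsen. Better tradeoffs for exact distance oracles in planar graphs. SODA, 2018.

[12] M. Henzinger, P. Klein, S. Rao and S. Subramanian. Faster shortest-path algorithms for planar graphs. *J. Comput. Syst. Sci.*, 1997.

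[13] P. Klein. Multiple-source shortest paths in planar graphs. SODA, 2005.

[14] P. Klein, S. Mozes and C. Sommer. Structured recursive separator decompositions for planar graphs in linear time. STOC, 2013.

[15] H. Le and C. Wulff-Nilsen. Optimal approximate distance oracle for planar graphs. FOCS, 2021.

[16] Y. Long and S. Pettie. Planar distance oracles with better time-space tradeoffs. SODA, 2021.

[17] S. Mozes and D. Prigan. Distances in planar graphs are almost for free! arXiv:2603.26313, 2026.

[18] S. Mozes and C. Sommer. Exact distance oracles for planar graphs. SODA, 2012.

[19] K. Mulmuley, U. Vazirani and V. Vazirani. Matching is as easy as matrix inversion. *Combinatorica*, 1987.

[20] J. I. Munro, R. Raman, V. Raman and S. S. Rao. Succinct representations of permutations and functions. *Theoret. Comput. Sci.*, 2012.

[21] Y. Nussbaum. Improved distance queries in planar graphs. WADS, 2011.

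# APPENDIX
## A. PROOFS
In A.1 and A.2, all nodes and links belong to the coarse tree. The *position* of a vertex on a path is the number of arcs before it.

### A.1 Near pairs
LEMMA 9. *There is a set of $O(mn)$ stored pairs, each kept with the length and arc count of its shortest path, and a structure of $O(mn)$ pointers, such that the following are fast for every near pair $p,q\in K(R)$:*

1. *Write $\pi(p,q)$ as a concatenation of stored pairs.*
2. *For any link $e$ at $R$, find the first and last vertices of $\pi(p,q)$ in $\partial e$, with their positions, or report that there are none.*

PROOF. Store all ordered pairs within each leaf and, as in [10], within each boundary $\partial e$. There are $O(n)$ such pairs per level. This settles the case in which $R$ is a leaf, since $x$ lies on $\pi(p,q)$ exactly when $d(p,x)+d(x,q)=d(p,q)$.

Let $R$ be any other node, and write $K=K(R)$ and $h=k^2$. A vertex outside $K$ lies in only one branch at $R$, and the two ends of an edge lie in a common branch. Hence two consecutive $K$-vertices of any path lie in a common branch. Both belong to the boundary of the link leading to that branch, so they form a stored pair.

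Suppose that $|K|>kh^2$. The set $K$ induces $O(k)$ components, so we can partition it into $b=O(|K|/h^2)$ connected blocks of size $O(h^2)$. Fix $p\in K$. Say that a block $X$ *needs* a different block $X'$ if, for some $x\in X$, one of the last $h$ vertices of $K$ before $x$ on $\pi(p,x)$ belongs to $X'$.

We claim that there are $O(hb)$ such ordered pairs of blocks. The argument is that of Clarkson and Shor [7]. For each pair, choose a downward path in $T_p$ from $X'$ to $X$ whose interior avoids both blocks and has at most $h-1$ vertices of $K$. Select each block independently with probability $1/h$. The pair *survives* if its two blocks are selected and no block meeting the interior of its path is selected. This has probability at least $h^{-2}(1-1/h)^{h-1}\ge 1/(3h^2)$.

Assign each vertex to the block of its nearest ancestor in $T_p$, itself included, that lies in a selected block, if there is such an ancestor. The resulting sets are disjoint and connected. Each surviving pair gives an edge between two of them. By planarity, the number of surviving ordered pairs is at most six times the number of selected blocks. Taking expectations proves the claim.

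Next we *mark* vertices for the source $p$, in two ways.

- Classify each $x\in K$ by the number of $K$-vertices on $\pi(p,x)$, modulo $h$, and mark the least frequent residue class.
- Mark every vertex of each block that needs more than $h^2$ blocks.

The first rule marks at most $|K|/h$ vertices. The second applies to $O(b/h)$ blocks, so it marks $O(|K|/h)$ vertices. For every other block, store the list of blocks it needs. These lists take $O(|K|/h)$ pointers.

For each marked $x$, make $(p,x)$ a stored pair, and keep its answers to operation 2 for all $O(k)$ links at $R$. By Lemma 2, $\sum_R|K(R)|^2=O(kn)$ on each level. So each level has $O(kn/h)=O(n/k)$ such pairs, and they use $O(n)$ pointers. If $|K|\le kh^2$, we mark nothing.

Now consider a query $(p,q)$, where $q\ne p$ is unmarked. If $|K|\le kh^2$, let $W=K$. Otherwise let $W$ consist of $p$, the block of $q$, and the blocks it needs. In both cases $|W|=k^{O(1)}$. Form a graph on $W$ whose arcs are the stored pairs just described for $R$ and $p$, with their lengths.

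Let $a$ be the last marked vertex of $\pi(p,q)$, or $p$ if there is none. Then $W$ contains $a$ and all later $K$-vertices of the path; when $W\ne K$, this follows from the first marking rule. Hence the distance from $p$ to $q$ in the small graph is $d(p,q)$.

Find all vertices on shortest paths from $p$ to $q$ in the small graph, and sort them by distance from $p$. By uniqueness, they all lie on $\pi(p,q)$. They include $a$ and every later $K$-vertex, so we can identify these vertices. They give the decomposition in operation 1. Together with the answers kept for $(p,a)$, they also answer operation 2. □

### A.2 Path Lemma
LEMMA 10. *With $O(m^2n)$ further pointers, the following are fast for a path given as a chain:*

1. *Find the vertex at a given position.*
2. *Decide whether the path meets a given piece of the coarse tree.*
3. *Decide whether a given vertex is on the path, and if so find its position.*

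PROOF. For each stored pair with at least two arcs, cut its path at a middle vertex. Keep each half as a chain of $O(m)$ near pairs. To find a position, expand the chain into stored pairs by Lemma 9, use the arc counts to select one, and continue in the appropriate half. After $O(\log n)$ rounds, one arc remains.

For operation 2, treat each near pair $p,q\in K(R)$ separately, and let $Q$ be the given piece. If $Q$ is $R$ or an ancestor of $R$, then it contains $p$. Otherwise, walk in the coarse tree from $R$ to $Q$.

At each link $e$ of the walk, $p$ and $q$ lie on the tail side, and all vertices of $Q$ lie on the head side. By Separation, every vertex of $Q$ on $\pi(p,q)$ lies between the first and last vertices of that path in $\partial e$, inclusive. If there are no such vertices, answer no. Otherwise replace $p,q$ by these two vertices, which form a near pair at the next node. If the walk reaches $Q$, then $p\in\partial Q$ and the answer is yes.

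For operation 3 and a vertex $x$, make the same walk to $\mathrm{leaf}(x)$, keeping track of the position of $p$. At the end, $p$, $q$ and $x$ belong to one leaf, and its stored pairs give the answer. □

PROOF OF THE PATH LEMMA. Lengths are given by Lemma 9.

Two shortest paths from $z$ agree on a prefix and share no later vertex. We find that prefix by binary search on positions. If it is one of the two paths, then the endpoint of that path comes first. Otherwise, the cyclic order of edges at its last vertex decides $\preceq_z$.

It remains to locate a face $\varphi$ with respect to a cycle $C$. By Lemma 10, we can test whether a vertex is on $C$ and find its two neighbors on $C$. If $\varphi$ has a vertex on $C$, the cyclic order at that vertex gives the answer.

Otherwise, we descend the coarse tree. We maintain a piece $Q$ that meets $C$, and a vertex $y$ of $Q$ joined to $\varphi$ by a path that avoids $C$. Initially $Q=G$, and $y$ is a vertex of $\varphi$.

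Since $Q$ is connected, so is the intersection graph of its children. We store a spanning tree of that graph, with one shared vertex for each of its edges. This takes $O(n)$ pointers over all pieces.

First find a child that contains $y$. If $y\in K(Q)$, use the boundary lists; otherwise use $\mathrm{leaf}(y)$. Then follow the spanning tree towards a child that meets $C$, and stop at the first child that does. This child is the new $Q$. If we moved, the shared vertex through which we entered it is the new $y$. The children passed on the way are connected and avoid $C$, so the invariant holds.

At a leaf, walk from $y$ inside the leaf until an edge enters $C$. The cyclic order at the end of that edge gives the side of $y$, and hence of $\varphi$. □

### A.3 Bucket Lemma
PROOF OF THE BUCKET LEMMA. If $z\in S$, use the single bucket $\{z\}$. Otherwise, if $|S|\le t$, use the single bucket $S$. Neither case needs any storage.

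In the remaining case, partition $S$ into $b=O(|S|/t)$ connected blocks of size $O(t)$. The partition depends only on $e'$. Color each vertex $x$ by the block containing the first vertex of $S$ on $\pi(z,x)$, if there is one. Give each corner of a face the color of its vertex. The tour of $T_z$ passes every corner once.

The uncolored vertices form a subtree of $T_z$ that contains $z$ and avoids all blocks. The colored vertices form monochromatic subtrees, each hanging from that subtree by an edge that enters its block. By Lemma 1, the colored corners form $O(b)$ runs along the tour. Mark the first corner of each run and the first corner of the tour.

The edges outside $T_z$ form a spanning tree $T^*$ of the dual graph, of degree at most three. Call a face *special* if it has a marked corner, or is a branching node of the minimal subtree of $T^*$ spanning the faces with marked corners. Delete all edges of $T^*$ at special faces.

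This deletes $O(b)$ edges and leaves $O(b)$ components. Each component is either a single special face, or has no marked corner and is incident to at most two deleted edges.

We claim that each component has at most three colors. A single face has only three corners. For the other components, note that the tour changes face only when it crosses an edge outside $T_z$, and it crosses each such edge once in each direction. So the corners of such a component form at most two intervals of the tour. Neither interval contains a marked corner, so each has at most one color.

The bucket of a component is the union of the blocks whose colors occur in it. The buckets have size $O(t)$ and total size $O(|S|)$. Given $v$, take a fixed face $\varphi$ incident to $v$. The bucket of the component containing $\varphi$ includes the first vertex of $S$ on $\pi(z,v)$.

It remains to find that component. The components and the deleted edges form a tree of degree at most three, which has an edge-centroid decomposition of depth $O(\log n)$. The two sides of a deleted edge in $T^*$ are the two sides of its fundamental cycle in $T_z$. That cycle consists of the edge and two shortest paths, so we can store it in $O(m)$ pointers. Lemma 3 then guides the centroid search with $O(\log n)$ fast tests. The total storage is $O(mb)=O(m|S|/t)$ pointers. □
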